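# Optimal Convergence Rate for Grid Peeling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grid peeling repeatedly deletes the convex hull vertices of the grid points in a planar convex region. Experiments show that it approximates the affine curve-shortening flow, but the published error estimate covers only parabolas. It is shown here that, for every convex region of diameter at most one and grid spacing $h$, the maximum error in arrival time is $\mathcal O(h^{1/3}\log^2(1/h))$ with an absolute constant. No smoothness of the boundary is assumed. Examples show that the exponent $1/3$ cannot be improved, even for smooth curves of positive curvature.

## 1 Introduction

The convex layers of a finite set are found by deleting the vertices of its convex hull until no points remain. They are used in robust statistics and in range searching. When the set consists of the grid points in a convex region, the procedure is called grid peeling. Eppstein, Har-Peled and Nivasch [10] observed that it follows the affine curve-shortening flow of computer vision [2, 15], in which a curve moves with the cube root of its curvature. They conjectured convergence and also asked for rigorous bounds on the accuracy. The second question is the subject of this paper.

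Several approximations of this flow are understood. Affine erosion [13] is monotone and consistent, which is the setting of the general theory in [6]. Peeling of random points converges to the flow by a homogenization argument of Calder and Smart [8].

Less has been published for grids. The $n\times n$ grid has $\Theta(n^{4/3})$ layers [12], and the same holds for dilates of a fixed convex region [10]. Yan [17] recently found the order $n^{2d/(d+1)}$ in dimension $d$. The closest earlier work is by Rote, Rüber and Saghafian [14]. They found polygonal chains that are translated exactly by peeling, determined the constant relating the two time scales, and proved an error bound $\mathcal O(h^{1/3}\log(1/h))$ for parabolas whose axis has rational direction.

The main result, Theorem 6.3, gives the error $\mathcal O(h^{1/3}\log^2(1/h))$ uniformly over all convex regions of diameter at most one. In particular, the $n\times n$ grid has $T_\square n^{4/3}+\mathcal O(n\log^2 n)$ layers, where $T_\square$ is the extinction time of the unit square. The exponent $1/3$ in the main result is optimal.

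The plan of the proof resembles the analysis of the Ordered Upwind Method by Shum, Morris and Khajepour [16]. There a front-advancing algorithm is described by a monotone scheme on a directionally complete stencil, a notion due to [1]. One of the two solutions is then scaled by a factor close to one, so that the consistency estimate excludes an interior contact.

For peeling, the stencil is the set of lattice vectors along which the support function moves by at most about one unit per step. It is consistent only after averaging over directions, so the test function has to be perturbed, as in [11]. The main new step is the construction of a perturbation that also varies slowly in time.

The flow and its estimates are given in section 2, and peeling is reviewed in section 3. Comparison properties of peeling are proven in section 4, and consistency in section 5. Section 6 contains the error bound, section 7 the examples, and section 8 some remaining questions.

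## 2 Problem Formulation

Lengths are measured in grid units, so the grid is $\mathbb Z^2$. Let $K\subset\mathbb R^2$ be a convex body (compact, convex, with non-empty interior) of diameter at most $N$. The letters $c,C$ denote positive absolute constants that may change between lines.

The **support function** of a set $A$ is $H_A(\nu)=\sup_{x\in A}\nu\cdot x$. A positively 1-homogeneous function $F$ is identified with its restriction to the unit circle, written as a function of the angle $\theta$. Define, in the sense of distributions,
$$\mathcal LF=F''+F,\qquad\text{and put}\qquad \widehat F(p)=F(p,-1).$$
The distribution $\widehat F''$ is obtained by carrying $\mathcal LF$ to the $p$-axis and multiplying by $(1+p^2)^{-1/2}$. Let
$$\alpha=\big(2\zeta(3)/\pi^2\big)^{1/3},\qquad\text{so that}\qquad 3\alpha^3=\zeta(3)/\zeta(2).$$

**Theorem 2.1** [3, 4]. *There are $T\in(0,\infty)$ and a unique family of convex bodies $K_\tau$, $0<\tau<T$, with the following properties. The boundaries are smooth, have curvature $\kappa>0$, and move inward with normal speed $\alpha\kappa^{1/3}$. The bodies tend to $K$ as $\tau\to0$ and to a point as $\tau\to T$. If $\partial K$ is smooth with positive curvature, the family is smooth up to $\tau=0$.*

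The flow preserves inclusion and commutes with area-preserving affine maps. Dilation by $n$ multiplies times by $n^{4/3}$. Comparison with the John ellipses gives
$$c\,(T-\tau)^{3/2}\le \operatorname{area}K_\tau\le C\,(T-\tau)^{3/2}.\tag{1}$$
Let $K_T$ be the limit point, $K_\tau=K$ for $\tau\le0$, and $K_\tau=\emptyset$ for $\tau>T$.

**Definition 2.2.** Let $H(\cdot,\tau)$ be the support function of $K_\tau$. The **speed** is $s(\theta,\tau)=-\partial_\tau H$. Its 1-homogeneous extension to the plane is denoted $r(x,\tau)$.

Since $\mathcal LH$ is the radius of curvature,
$$\mathcal LH=\alpha^3s^{-3},\qquad \widehat H''=\alpha^3\widehat r^{\,-3},\qquad 3\alpha^3\partial_\tau s=s^4\mathcal Ls.\tag{2}$$

**Lemma 2.3.** *Let $0<\tau<T$ and $m(\tau)=\min\{\tau,T-\tau\}$. Then*

1. *$H(\theta,0)-H(\theta,\tau)\ge c\tau^{3/2}/N$ and $s\ge c\sqrt\tau/N$,*
2. *$s^2+s'^2\le CN^2/m(\tau)^2$,*
3. *$|\partial_\tau(s^{-2})|\le CN^2/m(\tau)^2$.*

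*Proof.* The function $\tau^{1/4}s$ is non-decreasing in $\tau$. This Harnack inequality [9] follows from the scaling argument of [7]. For $\lambda>1$, the function $\lambda^{1/4}s(\theta,\lambda\tau)$ solves the last equation in (2) with larger initial values, so it dominates $s$. The argument is applied from a positive starting time, which is then sent to zero.

**Part 1.** Let $x_0\in K$ be extreme in the unit direction $\nu$, and let $R\ge N$. The disc with centre $x_0-R\nu$ and radius $R+N^2/(2R)$ contains $K$. Its radius decreases at rate at least $\alpha(2R)^{-1/3}$, so
$$H(\nu,0)-H(\nu,\tau)\ge\alpha\tau(2R)^{-1/3}-N^2/(2R).$$
Take $R$ to be a large constant times $N^3\tau^{-3/2}$, which exceeds $N$ by (1). This gives the first bound. By the Harnack inequality the left side is at most $\frac43\tau s(\nu,\tau)$, which gives the second.

**Part 2.** Write $m=m(\tau)$. Since $\int_\tau^{\tau+m}s\le N$, the Harnack inequality gives $s\le2N/m$. It also gives
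$$\mathcal Ls\ge-C/(\tau s^3).\tag{3}$$
Suppose $s'(\theta)>0$; the other sign is symmetric. Multiply (3) by $2s'$ and integrate from $\theta$ to the next zero of $s'$. This yields $s^2+s'^2\le\max s^2+C/(\tau s^2)$ at $\theta$, and Part 1 applies.

**Part 3.** Put $q=s\mathcal Ls$, so that $3\alpha^3\partial_\tau(s^{-2})=-2q$. By (3) and Part 1, $q\ge-CN^2/\tau^2$. For the upper bound, let $G=s^2+s'^2$ and $\mathcal D=3\alpha^3\partial_\tau-s^4\partial_\theta^2-6s^3s'\partial_\theta$. Differentiating (2) gives
$$\mathcal Dq=s^2\big[4q^2+(6s'^2-2s^2)q\big],\qquad \mathcal DG=s^2\big[-2q^2+4(s^2-s'^2)q\big].$$
Hence $F=q+3G$ satisfies $\mathcal DF\le-s^2F^2$ wherever $F\ge100G$. On $[\tau-m/2,\tau]$ one has $G\le CN^2/m^2$ and $s^2\ge cm/N^2$. There $\max_\theta F$ decreases at rate at least $cmN^{-2}(\max_\theta F)^2$ whenever it exceeds $CN^2/m^2$. Therefore $F\le CN^2/m^2$ at time $\tau$. $\square$

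## 3 Review of Grid Peeling

**Definition 3.1.** The **peeling operator** acts on $S\subset\mathbb Z^2$ by
$$PS=\{z\in S: z\in\operatorname{conv}(S\setminus\{z\})\}.$$
The set $S$ is **lattice-convex** if $S=\mathbb Z^2\cap\operatorname{conv}S$. A **peeling sequence** is $S_k=P^kS_0$ with $S_0$ finite and lattice-convex. Its support functions are denoted $H_k$.

The operator $P$ preserves inclusion and lattice-convexity. It commutes with lattice translations and with rotations by right angles.

**Definition 3.2** [14]. For an integer $t\ge1$, take the vector $\lfloor t/b\rfloor(b,a)$ for each reduced fraction $a/b$ with $1\le b\le t$. Join these vectors in order of slope to form a convex chain with vertices in $\mathbb Z^2$. The **grid parabola** $\Gamma_t$ is the set of lattice points on or above this chain. Let $t^*=t$ for odd $t$, and $t^*=t+1$ for even $t$.

The function $f_t=\widehat H_{\Gamma_t}$ satisfies
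$$f_t''=\sum_{b=1}^t\ \sum_{a\in\mathbb Z}\frac{b}{\gcd(a,b)}\,\delta_{a/b}.\tag{4}$$
This measure has period one. Its mass per period is denoted $\sigma_t$.

**Theorem 3.3** [14]. *$P^{t^*}\Gamma_t=\Gamma_t+(0,1)$, and $\sigma_t\sim\alpha^3t^3$ as $t\to\infty$.*

## 4 Properties of the Peeling Operator

Peeling is first shown to be monotone locally in the normal direction.

**Lemma 4.1** (Monotonicity). *Let $S,S'\subset\mathbb Z^2$ be finite, with $S'$ lattice-convex, and let $I$ be a compact interval. Suppose $\widehat H_S\le\widehat H_{S'}$ on $I$, and $\widehat H_{PS}\le\widehat H_{PS'}$ at the endpoints of $I$. Then $\widehat H_{PS}\le\widehat H_{PS'}$ on $I$.*

*Proof.* Let $\mathcal C$ be the closed cone generated by $I\times\{-1\}$. Suppose $z\in PS$, $\nu\in\mathcal C$ and $\nu\cdot z>H_{PS'}(\nu)$. The endpoint condition shows that $PS'$ is non-empty.

Since $z\notin PS'$, the point $z$ lies outside $\operatorname{conv}S'$ or is a vertex of it. Thus $\nu'\cdot z\ge H_{S'}(\nu')$ for an open set of $\nu'$. Choose such a $\nu'$ that is not orthogonal to any non-zero difference of points of $S$. Since $z$ is not a vertex of $\operatorname{conv}S$, it follows that $H_S(\nu')>\nu'\cdot z$. Hence $\nu'\notin\mathcal C$.

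The function $\xi\mapsto\xi\cdot z-H_{PS'}(\xi)$ is concave, positive at $\nu$ and non-negative at $\nu'$. It is therefore positive where the segment from $\nu$ to $\nu'$ leaves $\mathcal C$. That point is a non-zero point of $\partial\mathcal C$, which contradicts the endpoint condition. $\square$

For a box $I\times\{k_1,\dots,k_0\}$, the **parabolic boundary** consists of the points with $k=k_1$ or $p\in\partial I$. In statements containing $\pm$, either the upper or the lower signs are taken throughout.

**Lemma 4.2.** *Let $S_k$ be a peeling sequence with $S_{k_0}\ne\emptyset$, and let $|I|\le2$. Let $W(p,k)=f_t(p)+\psi(p)-k/t^*$ with $\psi$ affine. If $\pm(W-\widehat H_k)\ge\beta$ on the parabolic boundary, then $\pm(W-\widehat H_k)\ge\beta-4$ on the whole box.*

*Proof.* By Theorem 3.3, $\widehat H_{P^j\Gamma_t}$ is within 1 of $f_t-j/t^*$. Translation by $z\in\mathbb Z^2$ adds $z_1p-z_2$, and every affine function is within 1 of such a function on $I$. Hence some lattice translate $\Gamma$ of $\Gamma_t$ has $\widehat H_{P^{k-k_1}\Gamma}$ within 2 of $W\mp(\beta-2)$ on the box.

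Intersecting $\Gamma$ with a large square does not change these values. Indeed, the relevant maxima are attained in a bounded set, and the survival of a point for finitely many steps is witnessed by finitely many points. Lemma 4.1 and induction on $k$ now carry the ordering of the two sequences from the parabolic boundary to the box. $\square$

A cruder estimate is needed at the beginning and end of the flow. Its proof uses the choice of signs in Bang's solution of the plank problem [5].

**Lemma 4.3.** *Suppose a closed half-plane meets $K$ in a cap of area $A>0$. For any $S\subset K\cap\mathbb Z^2$, no point of the cap remains after $C(A^{2/3}+N)$ peeling steps.*

*Proof.* Let $R=\sqrt A$. Choose area-preserving affine coordinates in which $K\subset\{x_2\ge0\}$, the cap is $K\cap\{x_2\le R\}$, and $(0,0),(0,R)\in K$. A triangle in the cap has area at most $R^2$. By convexity,
$$|x_1|\le2\max\{R,x_2\}\quad\text{on }K.$$
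Lengths in the rest of this proof refer to these coordinates.

The cap has area $R^2$ and lies in a $4R\times R$ rectangle, so it contains a disc of radius $cR$. Since $K$ had diameter at most $N$ originally, every non-zero lattice vector has length at least $cR/N$. Non-parallel lattice vectors have determinant at least one in absolute value. Hence at most two primitive vectors are shorter than 1, and at most $C\rho^2$ have length at most $\rho$ when $\rho\ge1$.

Let $a=c\min\{R^{2/3},R^2/N\}$ with $c$ small. Let $Y$ be the set of sums $\sum\varepsilon_z\,a z/|z|^2$ over primitive $z$ with $|z|^2\le a$, for all choices of signs $\varepsilon_z$. Every $y\in Y$ satisfies $|y|\le Ca(\sqrt a+N/R)\le R$. Define
$$\Phi(x)=\max_{y\in Y}|x+y-(0,200R)|^2 .$$
Let $q=x+y-(0,200R)$ at a maximizer. Reversing one sign cannot increase $|q|$, so $|q\cdot z|\ge a$ for all the vectors $z$ above. Consequently, for distinct lattice points $x,x'$,
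$$q\cdot(x'-x)\ge0\quad\Longrightarrow\quad\Phi(x')\ge|q+x'-x|^2\ge\Phi(x)+a.\tag{5}$$

Let $F$ be the maximum of $\Phi$ over the remaining points with $x_2\le4R$. While the cap contains a remaining point, $F\ge(199R)^2$. Consider a remaining point $x$ with $x_2\le4R$ and $\Phi(x)>F-a$. Then $|q_1|\le9R$. Also $x_2<3R$, because otherwise $\Phi(x)\le(9^2+198^2)R^2<F-a$.

Every other remaining point $x'$ satisfies $q\cdot(x'-x)<0$. For $x_2'\le4R$ this follows from (5). For $x'_2>4R$,
$$q\cdot(x'-x)\le9R(2x_2'+6R)-196R(x_2'-3R)<0.$$
Thus $x$ is a vertex, and $F$ falls by at least $a$ in each step. Initially $F\le CR^2$, so the cap is emptied within $CR^2/a\le C(A^{2/3}+N)$ steps. $\square$

## 5 The Stencil and its Consistency

Fix $\tau_*\in(0,T)$. Put $m=m(\tau_*)$ and $J=[\tau_*-m/2,\tau_*+m/2]$. By Lemma 2.3, there is an absolute $C_0$ such that, with $\Lambda=C_0N/m$,
$$s\ge c\sqrt m/N,\qquad |\nabla r|=(s^2+s'^2)^{1/2}\le\Lambda,\qquad|\partial_\tau(s^{-2})|\le C\Lambda^2\quad\text{on }J.\tag{6}$$
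Let $L=N\log N$ and $\eta=\Lambda\log N=C_0L/m$. The following is assumed.

**(A)** $N\ge N_0$ and $m\ge ML$, where $N_0$ and $M$ are large absolute constants.

Thus $\eta$ is as small as desired. The constants in Theorem 5.2 and Lemmas 6.1 and 6.2 do not depend on $M$.

**Definition 5.1.** For $x\ne0$, let $e_x$ be the point mass of size $|x|$ at the angle $\theta_x$ of $x$, and let $e_0=0$. The **stencil** at level $\lambda$ and time $\tau$ is $\{v\in\mathbb Z^2\setminus\{0\}:r(v,\tau)\le\lambda\}$. The **numerical radius of curvature** is the measure
$$\mu_\lambda=\sum_{v\text{ in the stencil}}\frac{e_v}{\gcd(v)} .$$

On the $p$-axis, $\mu_\lambda$ becomes the sum (4) with the condition $b\le t$ replaced by $b\,\widehat r(a/b)\le\lambda$. Near any one direction it therefore describes a grid parabola. It is purely atomic, so it can be compared with $\mathcal LH$ only after $H$ is perturbed.

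**Theorem 5.2** (Consistency). *Assume (A). There are levels $\lambda^\pm=1\pm C_1\eta$ and continuous functions $\Psi^\pm(\theta,\tau)$, Lipschitz in $\tau\in J$, such that*
$$\pm(\mu_{\lambda^\pm}-\mathcal L\Psi^\pm)\ge\eta\,\mathcal LH,\qquad|\Psi^\pm-H|\le C\sqrt m\log N,\qquad|\partial_\tau\Psi^\pm+s|\le C\eta s.$$

*Proof.* Define $g$ by $\sum_{d\mid n}g(d)=1/n$. It is multiplicative, with $g(p^j)=p^{-j}-p^{1-j}$ at prime powers. Hence $|g|\le1$ and $\sum_d g(d)d^{-2}=\zeta(3)/\zeta(2)=3\alpha^3$. For $\lambda\in[3/4,5/4]$,
$$\mu_\lambda=\sum_{d\ge1}g(d)\sum_{v\in d\mathbb Z^2,\ r(v)\le\lambda}e_v=\mu^{\rm head}+\mu^{\rm tail},$$
where the head contains the terms with $d\le Q=1/(10\Lambda)$. The estimates below are uniform in $\lambda$.

**Step 1: Interpolation of the head.** Let $\phi_{d,v}$, $v\in d\mathbb Z^2$, be the bilinear hat functions of the grid $d\mathbb Z^2$. They are non-negative, have integral $d^2$, and reproduce affine functions. By (6),
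$$d^{-2}\!\!\int_{r\le\lambda-2\Lambda d}\!\!\phi_{d,v}\,dx\ \le\ \mathbf 1_{r(v)\le\lambda}\ \le\ d^{-2}\!\!\int_{r\le\lambda+2\Lambda d}\!\!\phi_{d,v}\,dx.\tag{7}$$

Each grid cell lies in a closed quadrant, so the directions of its non-zero points form an arc of length at most $\pi/2$. For $x$ in a cell and a unit vector $\nu$ in that arc, put
$$w_{d,x}(\nu)=\sum_v\phi_{d,v}(x)\det(v,\nu)_+-\det(x,\nu)_+ .$$
Put $w_{d,x}=0$ outside the arc. The displayed expression also vanishes just outside the arc, since $\sum_v\phi_{d,v}(x)v=x$. Therefore
$$\mathcal Lw_{d,x}=\sum_v\phi_{d,v}(x)e_v-e_x,\qquad|w_{d,x}|\le\sqrt2\,d.\tag{8}$$

Let $\lambda_d=\lambda\mp2\Lambda d\operatorname{sgn}g(d)$, which lies in $[0.55,1.45]$. Define
$$w_d=d^{-2}\int_{r\le\lambda_d}w_{d,x}\,dx,\qquad w=\sum_{d\le Q}g(d)w_d .$$
Polar coordinates and (2) give $\int_{r\le\lambda_d}e_x\,dx=\lambda_d^3\,\mathcal LH/(3\alpha^3)$. Moreover,
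$$\sum_{d\le Q}g(d)d^{-2}\lambda_d^3=3\alpha^3\lambda^3+\mathcal O\Big(\frac1Q+\Lambda\sum_{d\le Q}\frac1d\Big)=3\alpha^3\lambda^3+\mathcal O(\eta).$$
Together with (7) and (8), this yields
$$\pm(\mu^{\rm head}-\mathcal Lw-\lambda^3\mathcal LH)\ge-C\eta\,\mathcal LH.\tag{9}$$

**Step 2: Size of $w$ and $\partial_\tau w$.** Fix a unit vector $\nu$ and write $s=s(\nu,\tau)$. The value $w_{d,x}(\nu)$ vanishes unless $x$ belongs to
$$\Sigma=\{y\nu+\xi: y\ge0,\ |\xi|\le\sqrt2\,d\}.$$
On $\Sigma$, (6) gives $|r(x)-ys|\le0.15$. Since $d\le1/(10s)$, the area of $\Sigma\cap\{r\le\lambda_d\}$ is at most $Cd/s$. Hence $|w_d(\nu)|\le C/s$.

Points of $\Sigma$ on the curve $\{r=\lambda_d\}$ have $y\ge0.4/s$, so their directions lie in an arc of length $Cds$. Per unit angle, this curve sweeps area at the rate $\frac12\lambda_d^2|\partial_\tau(s^{-2})|\le C\Lambda^2$. Thus
$$|\partial_\tau w_d(\nu)|\le d^{-2}\cdot\sqrt2\,d\cdot Cds\cdot C\Lambda^2\le C\Lambda^2s.$$
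Summing over $d\le Q$ gives
$$|w|\le C/(\Lambda s),\qquad|\partial_\tau w|\le C\Lambda s.\tag{10}$$

**Step 3: The tail.** A vector occurring in the tail has the form $jdv$ with $v$ primitive, $d>Q$ and $jd\,r(v)\le\lambda$. This forces $r(v)\le13\Lambda$ and $j\le N$. For fixed $j$, the sum of $jd$ over these $d$ is at most $\lambda^2/(j\,r(v)^2)$. Hence
$$|\mu^{\rm tail}|\le C(\log N)\,\chi,\qquad \chi=\sum_{v\text{ primitive},\ r(v)\le13\Lambda}\frac{e_v}{r(v)^2}.\tag{11}$$

For primitive $v$, write $s_v=s(\theta_v,\tau)$ and define
$$\omega_v=\frac1{200}\Big(\frac{s_v}{\Lambda|v|}-\frac{s_v^2}{26\Lambda^2}\Big)_+,\qquad B(\theta,\tau)=\sum_v\Lambda s_v^{-3}\big(\omega_v-|\theta-\theta_v|\big)_+^2 .$$
Only vectors with $|v|<26\Lambda/s_v$ contribute. On the arc $|\theta-\theta_v|\le\omega_v$, one has $|s-s_v|\le s_v/200$.

These arcs are disjoint. Suppose those of $v\ne v'$ meet, with $|v|\le|v'|$. Then $s_v$ and $s_{v'}$ are within a factor of 2, and $|\theta_v-\theta_{v'}|\le3s_v/(200\Lambda|v|)$. However, $|\det(v,v')|\ge1$ gives
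$$|\theta_v-\theta_{v'}|\ge\frac1{|v||v'|}\ge\frac{s_v}{52\Lambda|v|},$$
which is a contradiction.

It follows that the absolutely continuous part of $\mathcal LB$ is at most $C\Lambda s^{-3}$. The atom of $\mathcal LB$ at $\theta_v$ is $-4\Lambda s_v^{-3}\omega_v$, which is at most $-|v|/(100\,r(v)^2)$ when $r(v)\le13\Lambda$. Thus $\mathcal LB\le C\Lambda\mathcal LH-\chi/100$. By (11), for a suitable $C'$,
$$\pm\mu^{\rm tail}\ge C'(\log N)\,\mathcal LB-C\eta\,\mathcal LH.\tag{12}$$
By (6), $|\partial_\tau\log s_v|\le C\Lambda^2s_v^2$, $\omega_v\le s_v/\Lambda$ and $|\partial_\tau\omega_v|\le C\Lambda s_v^3$. Therefore $B$ satisfies the bounds (10) as well.

**Step 4.** Set $\Psi^\pm=H+w\pm C'(\log N)B$. By (9) and (12),
$$\pm(\mu_\lambda-\mathcal L\Psi^\pm)\ge\big(\pm(\lambda^3-1)-C\eta\big)\mathcal LH.$$
The first assertion follows with $\lambda=1\pm C_1\eta$ and $C_1=C+1$. The other two follow from (10), since $1/(\Lambda s)\le C\sqrt m$. $\square$

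## 6 Grid Peeling Error Bound

As in [16], time is multiplied by a factor close to one in order to absorb the consistency error. Let $\gamma^\pm=1\mp C_2\eta$, where the absolute constant $C_2$ is chosen in the next proof.

**Lemma 6.1.** *Assume (A). Let $S_k$ be a peeling sequence, and let $\tau(k)=\tau(0)+\gamma^\pm k$ belong to $J$ for $0\le k\le k_0$. On the unit circle, suppose that*
$$\pm\big(\Psi^\pm(\cdot,\tau(k))-H_k\big)\ge0\qquad(0\le k\le k_0),$$
*and that the left side is at least 5 for $k=0$. Then the inequality is strict for $k=k_0$.*

*Proof.* The superscripts $\pm$ are dropped. Suppose equality holds in some direction. After a rotation by a multiple of $\pi/2$, this direction is that of $(p_0,-1)$ with $|p_0|\le1$. Put
$$r_0=\widehat r(p_0,\tau(k_0))\le\sqrt2\,\Lambda,\qquad I=[p_0-r_0,p_0+r_0],\qquad k_1=\max\Big\{0,\ k_0-\Big\lceil\frac1{\Lambda r_0}\Big\rceil\Big\}.$$
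By (6), $|\widehat r-r_0|\le\Lambda r_0$ on $I$ at time $\tau(k_0)$, and $\widehat r=r_0(1+\mathcal O(\Lambda))$ on $I\times[\tau(k_1),\tau(k_0)]$.

For the upper sign, let $t$ be the least odd integer not below $\lambda/((1-\Lambda)r_0)$. For the lower sign, let it be the greatest odd integer not above $\lambda/((1+\Lambda)r_0)$. Then $t^*=t$ and $1/t=r_0(1+\mathcal O(\eta))$.

Over $I$, the index set of (4) contains the stencil at time $\tau(k_0)$ in the first case, and is contained in it in the second. Theorem 5.2 and (2) give
$$\pm\big(f_t-\widehat\Psi(\cdot,\tau(k_0))\big)''\ge c\eta r_0^{-3}\quad\text{on }I.$$
Also, $-\frac{d}{dk}\widehat\Psi(p,\tau(k))=\gamma r_0(1+\mathcal O(\eta))$. The implied constants do not depend on $C_2$, so for $C_2$ large,
$$\pm\Big(\frac1t+\frac d{dk}\widehat\Psi(p,\tau(k))\Big)\ge\eta r_0 .$$

A supporting line at $p_0$ now provides an affine $\psi$ such that $W=f_t+\psi-k/t$ satisfies
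$$\pm\big(W(p,k)-\widehat\Psi(p,\tau(k))\big)\ge c\eta r_0^{-3}(p-p_0)^2+\eta r_0(k_0-k),$$
with equality at $(p_0,k_0)$. On $\partial I$ the right side is at least $c\eta/r_0\ge c\log N\ge5$. At $k=k_1>0$ it is at least $\eta/\Lambda=\log N\ge5$. If $k_1=0$, the margin 5 is given by hypothesis.

Hence $\pm(W-\widehat H_k)\ge5$ on the parabolic boundary. By Lemma 4.2 this quantity is at least 1 at $(p_0,k_0)$, where it equals zero. This is a contradiction. $\square$

**Lemma 6.2.** *Assume (A). Let $S_k$ be a peeling sequence and $0\le k\le m/8$.*

1. *If $S_0\subset K_{\tau_*}$, then $S_k\subset K_{\tau_*+k-C_3L}$.*
2. *If $\operatorname{conv}S_0\supset K_{\tau_*}$, then $\operatorname{conv}S_k\supset K_{\tau_*+k+C_3L}$.*

*Proof.* By Theorem 5.2 and (6), the functions $\Psi^\pm$ decrease in $\tau$, and there is $D=CL$ such that
$$H(\cdot,\tau+D)+5\le\Psi^\pm(\cdot,\tau)\le H(\cdot,\tau-D)-5\tag{13}$$
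on the unit circle whenever $\tau-D,\tau+D\in J$. For $M$ large, $D\le m/100$, and all times used below lie in $J$.

**Case 1.** Let $\tau(k)=\tau_*-D+\gamma^+k$. By (13), $H_0\le\Psi^+(\cdot,\tau(0))-5$. Suppose $k_0\le m/8$ is the first index at which $H_k\le\Psi^+(\cdot,\tau(k))$ fails. Since $H_{k_0}\le H_{k_0-1}$, there is $\xi\in(0,1]$ such that $H_{k_0}\le\Psi^+(\cdot,\tau(k_0)-\xi)$, with equality somewhere. This contradicts Lemma 6.1 for the times $\tau(k)-\xi$. There is therefore no failure, and (13) gives $H_k\le H(\cdot,\tau(k)-D)$.

**Case 2.** Let $\tau(k)=\tau_*+D+\gamma^-k$, so that $H_0\ge\Psi^-(\cdot,\tau(0))+5$. Suppose $k_0\le m/8$ is the first index at which $H_k\ge\Psi^-(\cdot,\tau(k))$ fails, and put $\tau'=\tau(k_0-1)+D$.

By (13), $\operatorname{conv}S_{k_0-1}$ contains the 5-neighbourhood of $K_{\tau'}$. The corners of every unit grid cell meeting $K_{\tau'}$ are interior to this hull, so they belong to $S_{k_0}$. Hence
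$$H_{k_0}\ge H(\cdot,\tau')\ge\Psi^-(\cdot,\tau'+D).$$
For some $\xi\in(0,2D]$, therefore, $H_{k_0}\ge\Psi^-(\cdot,\tau(k_0)+\xi)$ with equality somewhere. This contradicts Lemma 6.1 for the times $\tau(k)+\xi$. Thus $H_k\ge H(\cdot,\tau(k)+D)$.

In both cases $|\gamma^\pm-1|k\le C_2\eta m=C_0C_2L$, and the lemma follows. $\square$

**Theorem 6.3.** *There is an absolute constant $C$ with the following property. Let $N\ge2$, let $K$ be a planar convex body of diameter at most $N$, and let $S_k=P^k(K\cap\mathbb Z^2)$. Then for every integer $k\ge0$,*
$$K_{k+E}\subset\operatorname{conv}S_k\subset K_{k-E},\qquad E=CN\log^2N.$$

*Proof.* For $N<N_0$, both $T$ and the number of layers are bounded, so the result holds with $C$ large. If $T\le2ML$, then (1) and Lemma 4.3 show that there are at most $CL$ layers, and the result again holds. Suppose then that $N\ge N_0$ and $T>2ML$. Put $\tau_0=ML$.

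**Step 1: Start.** By Lemma 2.3, $K$ contains the 2-neighbourhood of $K_{\tau_0}$. Hence $\operatorname{conv}S_0\supset K_{\tau_0}$.

Consider the cap of $K$ beyond a supporting line of $K_{\tau_0}$, and let $A$ be its area. It contains an ellipse of area at least $A/4$. The centre of this ellipse is not in $K_{\tau_0}$, so comparison gives $A^{2/3}\le C\tau_0$. Applying Lemma 4.3 to every such cap gives $S_{k}\subset K_{\tau_0}$ for some $k\le CL$.

**Step 2: Iteration.** The inner and outer inclusions are propagated separately. While $T-\tau_j\ge ML$, apply Lemma 6.2 to the current set with $\tau_*=\tau_j$, for $\lfloor m(\tau_j)/8\rfloor$ steps. Set
$$\tau_{j+1}=\tau_j+\lfloor m(\tau_j)/8\rfloor\mp C_3L,$$
with the upper sign for the outer inclusion.

For $M$ large, the increment lies between $m(\tau_j)/10$ and $m(\tau_j)/4$. In each round, either $\tau_j$ grows or $T-\tau_j$ shrinks by a fixed factor. Since $T\le CN^{4/3}$, there are $\mathcal O(\log N)$ rounds. The accumulated difference between step number and flow time is $\mathcal O(L\log N)$. This proves both inclusions for all steps up to the end of the iteration.

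**Step 3: End.** When the iteration stops, $T-\tau_j<ML$. The inner inclusion holds at all later steps because $K_{k+E}$ is empty. For the outer inclusion, the remaining points lie in $K_{\tau_j}$, whose area is at most $CL^{3/2}$ by (1). By Lemma 4.3 they disappear within $CL$ further steps. $\square$

The theorem is now restated for a fixed region and a fine grid. Let $\Omega$ be a convex body of diameter at most one. Its **arrival time** is $V(x)=\sup\{\tau:x\in\Omega_\tau\}$. For $x\in\Omega\cap h\mathbb Z^2$, let $\widetilde V(x)$ be $h^{4/3}$ times the number of the step at which $x$ is deleted.

**Corollary 6.4.** *For $0<h\le1/2$,*
$$\max_{x\in\Omega\cap h\mathbb Z^2}|\widetilde V(x)-V(x)|\le Ch^{1/3}\log^2(1/h).$$
*In the setting of Theorem 6.3, the number of layers is $T+\mathcal O(N\log^2N)$. If $m(k)\ge2E$, the Hausdorff distance satisfies*
$$d_H(\operatorname{conv}S_k,K_k)\le CN^2\log^2N/m(k).$$

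*Proof.* Apply the theorem to $K=\Omega/h$ with $N=1/h$. Since $S_k$ is lattice-convex, the deletion step of each point is within $E+1$ of its arrival time. Multiplication by $h^{4/3}$ gives the first bound. The set $S_k$ is non-empty for $k\le T-E$ and empty for $k>T+E$, which gives the number of layers. The last bound follows from $s\le CN/m(k)$ on $[k-E,k+E]$. $\square$

For the dilates $n\Omega$ of a fixed body, the Hausdorff error at any fixed fraction of the extinction time is thus $\mathcal O(n^{2/3}\log^2n)$. This is again a relative error of order $1/3$. If $\partial\Omega$ is smooth with positive curvature, the speed is $\mathcal O(n^{-1/3})$ from time zero, and the bound holds uniformly for $0\le k\le T/2$.

## 7 Examples Attaining the Rate

The exponent in Theorem 6.3 is attained by the square $[0,n]^2$ with $n$ even. Its bottom row loses only its two end points in each step, so the midpoint survives $n/2$ steps. By Lemma 2.3, the arrival time of that point is zero. The error in arrival time is therefore at least $ch^{1/3}$.

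This error comes from a flat side. The next result shows that the exponent is also optimal in Hausdorff distance for a smooth curve. In its statement and proof, constants may depend on $\Omega$.

**Theorem 7.1.** *Let $\Omega$ be a convex body whose boundary is smooth, has positive curvature, and contains the arc $y=x^2/2$, $|x|\le3$. There are infinitely many integers $n$ such that, for $K=n\Omega$ and some $k\le T/2$,*
$$d_H(\operatorname{conv}S_k,K_k)\ge c\,n^{2/3}/\log n.$$

*Proof.* **Step 1: The flow stays close to a parabola.** For the flow of $\Omega$ itself, let $u=\widehat H-p^2/2+\alpha\tau$. On $|p|\le3$ and the first half of the lifetime, $u$ is bounded and vanishes initially. By (2), it solves $u_\tau=b\,u_{pp}$ with $0<b\le C$. The maximum principle gives
$$|u|\le Ce^{C\xi^2\tau-3\xi}\cosh(\xi p)\qquad\text{for every }\xi>0.$$
Take $\xi=2\log n$ and rescale. For $K=n\Omega$ this gives
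$$\widehat H(p,k)=\frac{np^2}2-\alpha n^{-1/3}k+\mathcal O(1)\qquad\text{for }|p|\le2,\quad k\le\frac{c\,n^{4/3}}{\log n}.\tag{14}$$

**Step 2: The speed of peeling is quantized.** Let $t$ be a large odd prime. By (4), $\sigma_t-\sigma_{t-1}=t^2-t+1$. Since $\sigma_t\sim\alpha^3t^3$, the middle third of $[\sigma_{t-1},\sigma_t]$ contains an integer $n$ for which
$$\delta=1/t-\alpha n^{-1/3}\qquad\text{satisfies}\qquad|\delta|\ge ct^{-2}.$$
If $\delta>0$, take $j=t$ and the upper signs. Otherwise take $j=t-1$ and the lower signs. In both cases $j^*=t$.

The function $f_j-\sigma_jp^2/2$ is the sum of an affine function and a continuous 1-periodic function $q$. Let $p_0\in[-\frac12,\frac12]$ minimize $\pm q$. Since $\pm(\sigma_j-n)\ge t^2/5$, there is an affine $\psi$ with
$$\pm\big(f_j+\psi-np^2/2\big)\ge t^2(p-p_0)^2/10,$$
and equality holds at $p_0$.

**Step 3: Comparison.** Let $k_0=\lfloor c't^2/(|\delta|\log t)\rfloor$, with $c'$ small enough that (14) applies and $|\delta|k_0\le t^2/10$. For large $t$, one has $k_0\le T/2$, and $S_{k_0}\neq\emptyset$ by Theorem 6.3. Let $e$ be the maximum of $|\widehat H_k(p)-\widehat H(p,k)|$ over $|p|\le2$ and $k\le k_0$.

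Put $W=f_j+\psi-k/t$ and $I=[p_0-1,p_0+1]$. By (14), $\pm(W-\widehat H_k)\ge-e-C$ on the parabolic boundary of $I\times\{0,\dots,k_0\}$. At $(p_0,k_0)$ the same quantity is at most $-|\delta|k_0+e+C$. Lemma 4.2 gives
$$2e\ge|\delta|k_0-C\ge ct^2/\log t .$$
Since $n\asymp t^3$ and $|(p,-1)|\le\sqrt5$, the theorem follows. $\square$

## 8 Conclusions and Future Work

The worst-case order of convergence of grid peeling to the affine curve-shortening flow on bounded convex regions is $1/3$. The upper bound is uniform in the region and allows corners and flat sides. It rests on a local comparison principle, the grid parabolas of [14], and a slowly varying perturbation that makes the lattice stencil consistent.

The exact power of the logarithm has not been determined. Theorem 7.1 relies on a parabolic arc with a rational axis, and it is not known whether the disc has a smaller error. In higher dimensions, Lemma 4.1 carries over unchanged, but the proof would need a replacement for the exact solutions of Theorem 3.3.
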